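\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\ft}{\widehat}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Sharp well-posedness for ILW]
{Sharp well-posedness and norm inflation\\ for the intermediate long wave equation}
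\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 37K10, 76B55}
\keywords{intermediate long wave equation; Benjamin-Ono equation; global well-posedness; norm inflation; Lax pair}

\begin{abstract}
We show that the intermediate long wave equation (ILW), on the real line or on the circle, is well-posed in $H^s$ if and only if $s>-\frac12$.
(i)~We prove global well-posedness in $H^s$ for $-\frac12<s<0$, previously known only on the circle, and in the larger space $H^{-\frac12,\sqrt{\log}}$. The solutions depend continuously on the depth, up to and including the deep-water limit.
(ii)~For all $s\le-\frac12$, the critical exponent included, we prove norm inflation with infinite loss of regularity at every initial datum.
Both results also hold for the Benjamin-Ono equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns real-valued solutions to the intermediate long wave equation (ILW)
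\begin{align}
\begin{cases}
\dt u-\mathcal G_\dl\dx^2u=\dx(u^2)\\
u|_{t=0}=u_0,
\end{cases}
\quad (t,x)\in\R\times\M,
\label{ILW}
\end{align}
where $\M=\R$ or $\T=\R/\Z$, and $\mathcal G_\dl$ has symbol $-i\big(\coth(\dl\xi)-\frac1{\dl\xi}\big)$. The equation models long internal waves in a stratified fluid of depth $\dl>0$; see \cite{joseph,KKD}. We allow the value $\dl=\infty$, for which $\mathcal G_\infty$ is the Hilbert transform and \eqref{ILW} is the Benjamin-Ono equation (BO):
\begin{align}
\dt u=\dx(|D|u+u^2),\qquad D=-i\dx.
\label{BO}
\end{align}
For $0<\dl\le\infty$, each $u_0\in H^\infty(\M)$ generates a unique global smooth solution \cite{ABFS}. By well-posedness in a larger space we mean that the solution map extends continuously to that space.

The scaling-critical regularity of BO is $s=-\frac12$. Global well-posedness of BO in $H^s$ for all $s>-\frac12$ is due to G\'erard, Kappeler, and Topalov \cite{GKT} on the circle, and to Killip, Laurens, and Vi\c{s}an \cite{KLV} on the line. The paper \cite{GKT} also proves ill-posedness in $H^{-\frac12}(\T)$. G\'erard and Topalov \cite{GT} extended the periodic BO flow to the space
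\begin{align}
X(\M)=H^{-\frac12,\sqrt{\log}}(\M)=\Big\{u:\ \Big(\tfrac{\log(2+|\xi|)}{1+|\xi|}\Big)^{\frac12}\,\ft u(\xi)\in L^2\Big\},
\label{X}
\end{align}
which contains $H^s(\M)$ for every $s>-\frac12$, and raised the corresponding question on the line.

For ILW, global well-posedness in $L^2(\R)$ was proved by Ifrim and Saut \cite{IS}, and in $H^s(\M)$, $s\ge0$, by Chapouto, Li, Oh, and Pilod \cite{CLOP}. Our starting point is the work of Chapouto, Forlano, Li, Oh, and Pilod \cite{CFLOP}. In both geometries, they obtained an a priori $H^s$-bound, growing exponentially in time, for $-\frac12<s<0$, and they showed that the solution map is discontinuous at a multiple of the Dirac mass for $s<-\frac12$. They left open whether ILW is well-posed for $-\frac12\le s<0$. Since then, Harrop-Griffiths, Killip, and Vi\c{s}an \cite{HGKV} have proved time-independent bounds and equicontinuity of orbits for $-\frac12<s\le0$. Gassot and Laurens \cite{GL} have proved global well-posedness and the deep-water limit in $H^s(\T)$ for $-\frac12<s<0$. Their proof uses the Birkhoff coordinates of the periodic BO equation and does not apply on the line. To our knowledge, well-posedness on the line has remained open for every $-\frac12<s<0$, and the case $s=-\frac12$ has remained open in both geometries.

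We settle these cases. Below, $P_{\le N}$ is the sharp projection onto the frequencies $|\xi|\le N$.

\begin{theorem}\label{THM:1}
Let $\M=\R$ or $\T$.

\smallskip\noindent
{\rm(i) (global well-posedness).} Let $Y=H^s(\M)$ with $-\frac12<s<0$, or let $Y=X(\M)$. For every $T>0$, the map $(\dl,u_0)\mapsto u$ defined by \eqref{ILW} for $u_0\in H^\infty(\M)$ has a unique continuous extension
\[
(0,\infty]\times Y\longrightarrow C([-T,T];Y).
\]
Moreover, if $Y=H^s(\M)$, any two solutions $u_1,u_2$ with depths $\dl_1,\dl_2\in[\dl_0,\infty]$, $\dl_0>0$, and with $\|u_j(0)\|_{H^s}\le R_0$ satisfy
\begin{align}
\sup_{|t|\le T}\|u_1(t)-u_2(t)\|_{H^{-3}}
\le C_{s,\dl_0,R_0,T}\Big(\|u_1(0)-u_2(0)\|_{H^s}^{s+\frac12}+|\dl_1^{-1}-\dl_2^{-1}|\Big).
\label{Holder}
\end{align}

\smallskip\noindent
{\rm(ii) (norm inflation).} Let $0<\dl\le\infty$ and $s\le-\frac12$. For every $u_*\in H^s(\M)$ and $\eps>0$, there exist a solution $u\in C(\R;H^\infty(\M))$ to \eqref{ILW} and a time $t\in(0,\eps)$ such that
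\begin{align}
\|u(0)-u_*\|_{H^s}<\eps
\qquad\text{and}\qquad
\|P_{\le2\pi}u(t)\|_{L^2}>\eps^{-1}.
\label{inflation}
\end{align}
On the circle, $u(0)$ can be chosen with the same mean as $u_*$.
\end{theorem}

Together with \cite{CLOP}, Theorem \ref{THM:1} shows that \emph{ILW is well-posed in $H^s(\M)$ if and only if $s>-\frac12$}. Continuity at $\dl=\infty$ in Part (i) is the deep-water limit. The existence of the flow in Part (i) was known for ILW in $H^s(\T)$ \cite{GL}, and for BO in $H^s(\M)$ and $X(\T)$ \cite{GKT,KLV,GT}. It appears to be new for ILW in $H^s(\R)$, $X(\R)$, and $X(\T)$, and for BO in $X(\R)$, the case raised in \cite{GT}. Since the growth in \eqref{inflation} occurs at bounded frequencies, the solution map is unbounded on every open subset of $H^s(\M)$ even as a map into $C([0,T];H^\sigma(\M))$, for any $\sigma\in\R$ and $T>0$. Ill-posedness in $H^{-\frac12}(\R)$ appears to be new for BO as well.

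We now describe the proof. As in \cite{IS,CLOP,CFLOP,GL}, we regard ILW as a perturbation of BO. Let $\alpha$ be the conserved mean of $u$ if $\M=\T$, and let $\alpha=0$ if $\M=\R$. Then
\begin{align}
v(t,x)=u\big(t,x+(\dl^{-1}-2\alpha)t\big)-\alpha
\label{Gal}
\end{align}
solves
\begin{align}
\dt v=\dx(|D|v+v^2)+A_\dl v,
\label{ILW2}
\end{align}
where $A_\infty=0$ and, for $\dl<\infty$, $A_\dl$ has the exponentially decaying symbol $i\xi q_\dl(\xi)$ with $q_\dl(\xi)=\xi\coth(\dl\xi)-|\xi|$. Part (i) will follow from a stability estimate for BO with a smooth forcing term $f$. Its key feature is that it is \emph{Lipschitz} in $f$, with a constant that needs no more than $X$-regularity of the solutions.

Let $(L,B)$ be the Lax pair of BO on the Hardy space, let $U(t)$ be the unitary flow generated by $B$, and let $S_\eta$ be multiplication by $e^{i\eta x}$. Put $\Ld=U^*LU$ and $Z(\eta)=U^*S_\eta^*U$. When $f=0$, the operator $\Ld$ is constant and $Z$ can be computed from it. This is how G\'erard \cite{Ger} derived his explicit formula for BO; see \cite{KLV,BKV} for the version with our choice of $B$, and \cite{GP,KLV2,GLen} for well-posedness results for other integrable equations based on such formulas. With a forcing term we have no explicit formula. However, $\dt\Ld$ is then a superposition of the operators $Z(\eta)$ and $Z(\eta)^*$, with the rapidly decaying weights $\ft f(\mp\eta)$. Thus $\Ld$ and $Z$ solve a closed system, to which we apply Gronwall's inequality in operator norms. This controls differences of solutions in a weak norm. As in \cite{KV,KLV,GL}, equicontinuity then gives convergence in the strong norm.

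For Part (ii), we use the same system on a short time scale, for data concentrated at a high frequency. There it expresses the low frequencies of the solution through a spectral measure of the initial Lax operator. The mechanism, found on the circle in \cite{GKT}, is that a potential which is small in $H^{-\frac12}$ can have a large negative eigenvalue. By an identity of Wu \cite{Wu}, each such eigenvalue contributes a fixed amount, and we superpose many of them.

\begin{remark}
(i) For $u\notin L^2$, the product $u^2$ need not be defined. As in \cite{GKT,KLV,GL}, the solutions in Theorem \ref{THM:1}\,(i) are unique as limits of smooth solutions. By continuity, they form a group and agree with the known solutions for $L^2$ data.

\smallskip\noindent
(ii) The integrability of ILW plays no role. For instance, the two-depth model of \cite{KKD} (see \cite[Remark 1.3]{CFLOP}) reduces, after rescaling time and amplitude, to \eqref{ILW2} with $A_\dl$ replaced by a convex combination of $A_{\dl_1}$ and $A_{\dl_2}$, and both proofs apply to it. We do use the smoothing of $A_\dl$, so we do not recover the results of \cite{GL} for general perturbations of order zero.
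\end{remark}

\section{Notations}\label{SEC:2}

We write $a\les b$ or $a=O(b)$ if $|a|\le Cb$. The allowed dependence of $C$ is specified in each argument. Let $\ft\M=\R$ with $d\mu=\frac{d\xi}{2\pi}$ if $\M=\R$, and let $\ft\M=2\pi\Z$ with the counting measure $\mu$ if $\M=\T$. In both cases,
\[
\ft f(\xi)=\int_\M f(x)e^{-i\xi x}dx,\qquad
f(x)=\int_{\ft\M}\ft f(\xi)e^{i\xi x}d\mu(\xi),\qquad
\jb{f,g}=\int_\M\overline fg\,dx.
\]
We set $\jb\xi=1+|\xi|$ and $P_{>N}=1-P_{\le N}$. For $\kk\ge1$, define
\begin{align}
\|f\|_{H^s_\kk}^2=\int(|\xi|+\kk)^{2s}|\ft f|^2d\mu,\qquad
\|f\|_{X_\kk}^2=\int_\kk^\infty\|f\|^2_{H_\tau^{-1/2}}\frac{d\tau}\tau=\int m_\kk|\ft f|^2d\mu,
\label{norms}
\end{align}
where
\[
m_\kk(\xi)=\int_\kk^\infty\frac{d\tau}{\tau(\tau+|\xi|)}=\frac{\log(1+|\xi|/\kk)}{|\xi|}.
\]
Different values of $\kk$ give equivalent norms. We use $\kk=1$ for the norms of $H^s$ and of the space $X$ in \eqref{X}. Since $(|\xi|+\kk)^{-1}\le m_\kk(\xi)\le\kk^{-1}$, we have
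\begin{align}
\kk^{-\frac12}\|f\|_{H^{-1/2}}\le\|f\|_{X_\kk}\le\kk^{-\frac12}\|f\|_{L^2}.
\label{X1}
\end{align}
We call a set $\Omega\subset X$ \emph{equicontinuous} if $\sup_{f\in\Omega}\|f\|_{X_\kk}\to0$ as $\kk\to\infty$. Such a set is bounded. Relatively compact subsets of $X$ are equicontinuous by Dini's theorem. So are bounded subsets of $H^s$ for $-\frac12<s<0$, because $m_\kk(\xi)\le C_s\kk^{-1-2s}\jb\xi^{2s}$.

Let $\Pi$ be the projection onto the frequencies $\xi\ge0$. We put $f_+=\Pi f$, $f_-=f-f_+$, and $H^s_+=\Pi H^s$, and define $L^2_+$ and $X_+$ in the same way. The norm of an operator from $H^p_+$ to $H^q_+$ is written $\|\cdot\|_{p\to q}$. Adjoints refer to the $L^2$ pairing, and integrals of operators are taken in the strong sense.

The Toeplitz operator with symbol $b$ is $T_bg=\Pi(bg)$. For $0\le\eta\in\ft\M$, we define on $L^2_+$
\[
S_\eta g=e^{i\eta x}g,\qquad S_\eta^*g=\Pi(e^{-i\eta x}g),\qquad E_\eta=1-S_\eta S_\eta^*.
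\]
Thus $E_\eta$ projects onto the frequencies in $[0,\eta)$. On the Fourier side, one sees that
\begin{gather}
DS_\eta=S_\eta(D+\eta),\qquad S_\eta^*D=(D+\eta)S_\eta^*,\qquad S_\eta^*T_bS_\eta=T_b,
\label{S1}\\
\|S_\eta\|_{r\to r},\ \|S_\eta^*\|_{r\to r}\le\jb\eta^{\frac12}\quad(r=\pm\tfrac12),\qquad
\|S_\eta\|_{-\frac12\to-3}\le\jb\eta^{-\frac52}.
\label{S2}
\end{gather}
If $b\in H^3$, with mean zero when $\M=\T$, then
\begin{align}
T_b=\int_{\eta>0}\big(\ft b(\eta)S_\eta+\ft b(-\eta)S_\eta^*\big)d\mu(\eta),
\qquad \int\jb\eta^2|\ft b(\eta)|d\mu(\eta)\les\|b\|_{H^3}.
\label{S3}
\end{align}
In particular, $T_b$ has norm $O(\|b\|_{H^3})$ on $H^{\pm1/2}_+$.

We need two elementary lemmas. The first is a version of the smoothing estimate in \cite{IS,CLOP,CFLOP}. The second is the Hilbert-Schmidt computation used by Talbut \cite{Tal}.

\begin{lemma}\label{LEM:A}
For $\dl_1,\dl_2\in[\dl_0,\infty]$, we have
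$\|(A_{\dl_1}-A_{\dl_2})f\|_{H^3}\le C_{\dl_0}|\dl_1^{-1}-\dl_2^{-1}|\,\|f\|_{H^{-3}}$.
In particular, $A_\dl:H^{-3}\to H^3$ is bounded uniformly in $\dl\ge\dl_0$.
\end{lemma}

\begin{proof}
The derivative of $q_\dl(\xi)$ with respect to $\dl^{-1}$ is $(\dl\xi/\sinh\dl\xi)^2$. For $\dl\ge\dl_0$, this is at most $(\dl_0\xi/\sinh\dl_0\xi)^2\le C_{\dl_0}\jb\xi^{-7}$.
\end{proof}

\begin{lemma}\label{LEM:T}
For $\kk\ge1$, we have $\|T_bg\|_{H^{-1/2}_\kk}\le2\|b\|_{X_\kk}\|g\|_{H^{1/2}_\kk}$.
\end{lemma}

\begin{proof}
The squared Hilbert-Schmidt norm of $(D+\kk)^{-\frac12}T_b(D+\kk)^{-\frac12}$ on $L^2_+$ is
\[
\int|\ft b(\zeta)|^2\int_{\xi\ge0}\frac{d\mu(\xi)}{(\xi+\kk)(\xi+\kk+|\zeta|)}\,d\mu(\zeta).
\]
The inner integral equals $\frac1{2\pi}m_\kk(\zeta)$ on the line. On the circle, it is at most $\frac1{\kk(\kk+|\zeta|)}+\frac1{2\pi}m_\kk(\zeta)\le2m_\kk(\zeta)$.
\end{proof}

\section{Global well-posedness}\label{SEC:3}

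Most of this section is devoted to the forced BO equation
\begin{align}
\dt u=\dx(|D|u+u^2)+f.
\label{fBO}
\end{align}
A \emph{smooth solution} on $[0,T]$ is a pair $(u,f)$ of real-valued functions in $C([0,T];H^\infty(\M))$ satisfying \eqref{fBO}. On the circle, we also require $u$ and $f$ to have mean zero. In both geometries we then have $u_-=\overline{u_+}$, so that $\|u\|=\sqrt2\|u_+\|$ for each norm in \eqref{norms}, and likewise for $f$.

\subsection{Lax pair for the forced BO equation}

We use the Lax pair in the form of \cite{KLV,CFLOP}:
\[
L_u=D+T_u,\qquad B_u=iD^2+2iT_{u_+}D+2iDT_{u_-}.
\]
The operator $L_u$ is self-adjoint on $L^2_+$ with domain $H^1_+$, and $B_u$ is skew-symmetric on $H^\infty_+$.

\begin{lemma}\label{LEM:Lax}
Let $(u,f)$ be a smooth solution on $[0,T]$.

\smallskip\noindent
{\rm(i)} The problem $\dt U=B_{u(t)}U$, $U(0)=1$, defines unitary operators $U(t)$ on $L^2_+$. For $g\in H^\infty_+$, both $U(t)g$ and $U(t)^*g$ belong to $C^1([0,T];H^\infty_+)$.

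\smallskip\noindent
{\rm(ii)} Let $\Ld(t)=U(t)^*L_{u(t)}U(t)$ and $w(t)=U(t)^*u_+(t)$. Then
\begin{align}
\Ld(t)=L_{u(0)}+\int_0^tU^*T_fU\,dt',\qquad
w(t)=u_+(0)+\int_0^tU^*f_+\,dt'.
\label{Ld}
\end{align}

\noindent
{\rm(iii)} For $0\le\eta\in\ft\M$, let $Z(t,\eta)=U(t)^*S_\eta^*U(t)$. Then, on $H^\infty_+$,
\begin{align}
\dt Z(t,\eta)=i\big(2\eta\Ld(t)+\eta^2\big)Z(t,\eta)+U^*S_\eta^*B_uE_\eta U,
\label{Z}
\end{align}
and
\begin{align}
\|B_uE_\eta\|_{0\to0}=\|E_\eta B_u\|_{0\to0}\le\eta^2+4\eta^{\frac32}\|u\|_{L^2}.
\label{BE}
\end{align}
On the circle, $B_uE_{2\pi}=E_{2\pi}B_u=0$.
\end{lemma}

\begin{proof}
(i) Write $B_ug=iD^2g+2\Pi(u\dx g)+2\Pi(g\dx u_-)$. Integration by parts gives
\[
|\operatorname{Re}\jb{D^kg,D^kB_ug}|\le C_k\|u\|_{H^{k+2}}\|g\|_{H^k}^2
\]
for every integer $k\ge0$, and the left-hand side vanishes for $k=0$. By frequency truncation, the equation $\dt g=B_ug$ is therefore uniquely solvable in $H^\infty_+$, forward and backward from any initial time. Its propagator is bounded on each $H^k_+$ and preserves the $L^2$-norm. This gives (i).

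(ii) Since $[D,T_b]=T_{Db}$, we have $B_u=i(L_u^2-T_{|D|u}-T_u^2)$. Hence
\[
[B_u,L_u]=T_{\dx|D|u}+2\big(T_{\dx u_-}T_u+T_uT_{\dx u_+}\big)=T_{\dx(|D|u+u^2)}.
\]
Also, $\Pi(u^2)=u_+^2+2\Pi(u_-u_+)$ gives $B_uu_+=\Pi\dx(|D|u+u^2)$. Therefore
\begin{align}
\dt L_u=[B_u,L_u]+T_f,\qquad \dt u_+=B_uu_++f_+,
\label{Lax}
\end{align}
and \eqref{Ld} follows.

(iii) By \eqref{S1}, $S_\eta^*B_uS_\eta=B_u+i(2\eta L_u+\eta^2)$. Multiplying on the right by $S_\eta^*$, we get
\[
[S_\eta^*,B_u]=i(2\eta L_u+\eta^2)S_\eta^*+S_\eta^*B_uE_\eta.
\]
Conjugating by $U$ gives \eqref{Z}. If $g=E_\eta g$, then $\|g\|_{L^\infty}\le\eta^{\frac12}\|g\|_{L^2}$, $\|Dg\|_{L^\infty}\le\eta^{\frac32}\|g\|_{L^2}$, and $T_{u_-}g$ has frequencies in $[0,\eta]$. This proves the bound on $B_uE_\eta$. On the circle, $E_{2\pi}$ projects onto the constants, which $B_u$ annihilates. The claims on $E_\eta B_u$ follow by taking adjoints.
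\end{proof}

\begin{lemma}\label{LEM:exist}
Let $u_0\in H^\infty$ and $f\in C([0,T];H^\infty)$ be real-valued, with mean zero if $\M=\T$. Then there is a smooth solution $(u,f)$ on $[0,T]$ with $u(0)=u_0$.
\end{lemma}

\begin{proof}
The classical energy method, based on
$\frac d{dt}\|u\|_{H^k}\le C_k\|\dx u\|_{L^\infty}\|u\|_{H^k}+\|f\|_{H^k}$ for the usual Sobolev norms,
gives a local smooth solution which persists as long as $\|u\|_{H^2}$ stays bounded. By \eqref{Lax},
\begin{align*}
(\dt-B_u)u_+&=f_+,\\
(\dt-B_u)L_uu_+&=T_fu_++L_uf_+,\\
(\dt-B_u)L_u^2u_+&=T_fL_uu_++L_u(T_fu_++L_uf_+).
\end{align*}
Since $B_u$ is skew-symmetric, the first equation bounds $\|u\|_{L^2}$, and the second then bounds $\|L_uu_+\|_{L^2}$. As $\|T_uu_+\|_{L^2}\les\|u\|_{L^2}^{3/2}\|Du_+\|_{L^2}^{1/2}$, this bounds $\|u\|_{H^1}$. The third equation now bounds $\|L_u^2u_+\|_{L^2}$. Finally, $D^2u_+=L_u^2u_+-T_uL_uu_+-DT_uu_+$ bounds $\|u\|_{H^2}$.
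\end{proof}

\subsection{Proof of Theorem \ref{THM:1}\,(i)}

Let $\Omega\subset X$ be equicontinuous and let $R,T>0$. We denote by $\Sol(\Omega,R,T)$ the set of smooth solutions $(u,f)$ on $[0,T]$ such that
\begin{align}
u(0)\in\Omega\qquad\text{and}\qquad
\|f(t)\|_{H^3}\le R\big(1+\|u(t)\|_{H^{-1/2}}\big)\quad\text{for }0\le t\le T.
\label{class}
\end{align}
We first state the two estimates on which the theorem rests. In them and in their proofs, all constants depend only on $\Omega$, $R$, and $T$.

\begin{lemma}\label{LEM:bd}
For $(u,f)\in\Sol(\Omega,R,T)$ and $0\le t\le T$, we have $\|u(t)\|_X+\|f(t)\|_{H^3}\les1$. Moreover, the operators $U(t)$, $U(t)^*$, and $e^{i\theta L_{u(0)}}$, $\theta\in\R$, have norm $O(1)$ on $X_+$ and on $H^r_+$ for $|r|\le\frac12$.
\end{lemma}

\begin{proposition}\label{PROP:stab}
Let $(u_1,f_1),(u_2,f_2)\in\Sol(\Omega,R,T)$ and $d=\|u_1(0)-u_2(0)\|_X$. Then, for $N\ge1$ and $0\le t\le T$,
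\begin{align}
\begin{split}
\|u_1(t)-u_2(t)\|_{H^{-3}}
&\les d\,\big(1+\|P_{\le N}u_1(0)\|_{H^{1/2}}\big)+\|P_{>N}u_1(0)\|_{H^{-1/2}}\\
&\quad+\int_0^t\|f_1-f_2\|_{H^3}\,dt'.
\end{split}
\label{stab}
\end{align}
\end{proposition}

We postpone their proofs to Subsection \ref{SEC:proofs}.

\begin{proof}[Proof of Theorem \ref{THM:1}\,(i)]
By the symmetry $u(t,x)\mapsto u(-t,-x)$, it suffices to work on $[0,T]$. Fix $\dl_0>0$ and an equicontinuous set $\Omega$. Let $u$ solve \eqref{ILW} with $\dl\in[\dl_0,\infty]$ and $u(0)\in\Omega\cap H^\infty$, and define $v$ by \eqref{Gal}. Removing the mean does not increase any norm in \eqref{norms}, so the data $v(0)$ form an equicontinuous set $\Omega'$. By Lemma \ref{LEM:A}, $(v,A_\dl v)\in\Sol(\Omega',R,T)$ for some $R=R(\dl_0)$.

For two such solutions, Lemmas \ref{LEM:A} and \ref{LEM:bd} give
\[
\|A_{\dl_1}v_1-A_{\dl_2}v_2\|_{H^3}\les\|v_1-v_2\|_{H^{-3}}+|\dl_1^{-1}-\dl_2^{-1}|.
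\]
We insert this in \eqref{stab}, apply Gronwall's inequality, and undo \eqref{Gal}. For the last step, note that $\|v(\cdot+y)-v\|_{H^{-3}}\le|y|\|v\|_{H^{-2}}$, and that the two means differ by at most $d=\|u_1(0)-u_2(0)\|_X$. We obtain
\begin{align}
\begin{split}
\sup_{0\le t\le T}\|u_1(t)-u_2(t)\|_{H^{-3}}
&\les d\,\big(1+\|P_{\le N}u_1(0)\|_{H^{1/2}}\big)+\|P_{>N}u_1(0)\|_{H^{-1/2}}\\
&\quad+|\dl_1^{-1}-\dl_2^{-1}|.
\end{split}
\label{weak}
\end{align}

Next, we control the high frequencies. By \eqref{Ld}, for $M\ge1$,
\[
v_+(t)=U(t)P_{>M}v_+(0)+U(t)\Big(P_{\le M}v_+(0)+\int_0^tU^*(A_\dl v)_+\,dt'\Big).
\]
The second term is $O(M^{\frac12})$ in $L^2$. Hence Lemma \ref{LEM:bd} yields, for $M,N\ge1$,
\begin{align}
\sup_{0\le t\le T}\|P_{>N}u(t)\|_Y\les\|P_{>M}u(0)\|_Y+M^{\frac12}\|P_{>N}\|_{L^2\to Y}.
\label{tail}
\end{align}
Here $\|P_{>N}\|_{L^2\to Y}\to0$ as $N\to\infty$.

Now let $u_n$ be smooth solutions to \eqref{ILW} with depths $\dl_n$, such that $(\dl_n,u_n(0))$ converges in $(0,\infty]\times Y$. The set $\Omega=\{u_n(0)\}$ is relatively compact in $Y$, hence equicontinuous, and $\sup_n\|P_{>M}u_n(0)\|_Y\to0$ as $M\to\infty$. By \eqref{weak}, the sequence $u_n$ is Cauchy in $C([0,T];H^{-3})$. Thus $P_{\le N}u_n$ is Cauchy in $C([0,T];Y)$ for each $N$. By \eqref{tail}, $P_{>N}u_n\to0$ in $C([0,T];Y)$ as $N\to\infty$, uniformly in $n$. Therefore $u_n$ converges in $C([0,T];Y)$.

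Interlacing two sequences shows that the limit depends only on $\lim(\dl_n,u_n(0))$. Since $H^\infty$ is dense in $Y$, this defines the extension, and a diagonal argument shows that it is continuous.

Finally, let $\Omega$ be the ball of radius $R_0$ in $H^s$ and put $d_s=\|u_1(0)-u_2(0)\|_{H^s}$. The first two terms on the right of \eqref{weak} are $O(d_sN^{\frac12-s}+N^{-\frac12-s})$. Taking $N=\max(1,d_s^{-1})$, or letting $N\to\infty$ if $d_s=0$, gives \eqref{Holder} for smooth solutions. The general case follows by continuity.
\end{proof}

\subsection{Uniform bounds and stability}\label{SEC:proofs}

\begin{proof}[Proof of Lemma \ref{LEM:bd}]
Fix $\kk$ so large that
\begin{align}
\kk^{-\frac12}+2\sup_{u_0\in\Omega}\|u_0\|_{X_\kk}\le\tfrac1{16}e^{-4RT}.
\label{kappa}
\end{align}
Suppose that $\|u(t)\|_{X_\kk}\le\frac18$ on some interval $[0,T_0]\subset[0,T]$. Let $t\le T_0$, $\tau\ge\kk$, and $g\in H^1_+$. By Lemma \ref{LEM:T},
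\begin{align}
\tfrac34\|g\|_{H^{1/2}_\tau}^2\le\jb{g,(L_{u(t)}+\tau)g}\le\tfrac54\|g\|^2_{H^{1/2}_\tau}.
\label{form}
\end{align}
From $\|f\|_{L^\infty}\le2\|f\|_{H^1}$, \eqref{class}, \eqref{X1}, and \eqref{kappa}, we have
\[
\int_0^{T_0}\|f\|_{L^\infty}dt\le2RT\big(1+\tfrac18\kk^{\frac12}\big)\le RT\kk^{\frac12}\le\tfrac14\kk.
\]
Hence \eqref{Ld} and \eqref{form} at time $0$ give
\[
\tfrac12\|g\|^2_{H^{1/2}_\tau}\le\jb{U(t)g,(L_{u(t)}+\tau)U(t)g}\le\tfrac32\|g\|^2_{H^{1/2}_\tau}.
\]
Comparing this with \eqref{form} for $U(t)g$, we see that $U(t)$ and $U(t)^*$ have norm at most $2$ in $H^{1/2}_\tau$. The same is true of $e^{i\theta L_{u(0)}}$, which preserves the quadratic form in \eqref{form} at time $0$. By duality and interpolation, these operators have norm at most $2$ in $H^r_\tau$ for $|r|\le\frac12$ and all $\tau\ge\kk$. By \eqref{norms}, they also have norm at most $2$ in $X_\kk$.

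The second identity in \eqref{Ld}, with \eqref{X1} and \eqref{class}, now yields
\[
\|u(t)\|_{X_\kk}\le2\|u(0)\|_{X_\kk}+4\int_0^t\|f\|_{X_\kk}dt'
\le2\|u(0)\|_{X_\kk}+4R\int_0^t\big(\kk^{-\frac12}+\|u\|_{X_\kk}\big)dt'.
\]
By Gronwall's inequality and \eqref{kappa}, $\|u(t)\|_{X_\kk}\le\frac1{16}$ on $[0,T_0]$. A continuity argument therefore allows us to take $T_0=T$. All the claims follow, since $\kk$ depends only on $\Omega$, $R$, and $T$.
\end{proof}

We turn to the comparison of two solutions $(u_j,f_j)\in\Sol(\Omega,R,T)$, $j=1,2$. Let $U_j,\Ld_j,w_j,Z_j$ be as in Lemma \ref{LEM:Lax}, and put $V=U_1-U_2$. For $p\in\{\frac12,-\frac12\}$, we use the operator norm
\[
\|K\|_{(p)}=\|K\|_{p\to-\frac12}+\|K\|_{\frac12\to-p}.
\]
By duality, $\|K^*\|_{(p)}=\|K\|_{(p)}$. If $G$ has norm at most $a$ on both $H^{1/2}_+$ and $H^{-1/2}_+$, then
\begin{align}
\|G\|_{(p)}\le2a,\qquad \|GK\|_{(p)}\le a\|K\|_{(p)},\qquad \|KG\|_{(p)}\le a\|K\|_{(p)}.
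\label{ideal}
\end{align}
By Lemma \ref{LEM:bd} and \eqref{S2}, this applies to $G=Z_j(t,\eta)$ with $a\les\jb\eta^{\frac12}$. Set
\[
\Delta_p(t)=\int_0^t\|\Ld_1(t')-\Ld_2(t')\|_{(p)}\,dt'.
\]
By \eqref{Ld} and \eqref{S3}, the operator $\Ld_1-\Ld_2$ is bounded on $L^2_+$ and on $H^{\pm1/2}_+$, uniformly on $[0,T]$, because the data are smooth. In particular, $\Delta_p$ is finite.

The next lemma is the main step. It shows that $\Delta_p$ controls both $Z_1-Z_2$ and $U_1-U_2$.

\begin{lemma}\label{LEM:comp}
For $p=\pm\frac12$, $0\le t\le T$, and $0\le\eta\in\ft\M$, we have
\begin{align}
\|Z_1(t,\eta)-Z_2(t,\eta)\|_{(p)}&\les\jb\eta^2\Delta_p(t),\label{C1}\\
\|V(t)\|_{p\to-3}&\les\Delta_p(t).\label{C2}
\end{align}
\end{lemma}

\begin{proof}
We suppress $t$ where possible. Each $Z_j(\cdot)$ is a semigroup of contractions on $L^2_+$ which preserves $H^\infty_+$ and tends strongly to $0$ as $\eta\to\infty$. On the line, it is strongly continuous. Since $S_hU_jZ_j(h)=(1-E_h)U_j$, we have
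\begin{align}
V-S_hVZ_2(h)=S_hU_1\big(Z_1(h)-Z_2(h)\big)+E_hV.
\label{V1}
\end{align}
Since $V(0)=0$, we also have
\begin{align}
E_hV(t)=\int_0^t\big(E_hB_{u_1}U_1-E_hB_{u_2}U_2\big)dt'.
\label{V2}
\end{align}

\smallskip\noindent
\emph{Case 1: $\M=\R$.} Define
\[
K=2i\int_0^t(\Ld_1-\Ld_2)\,dt',\qquad\text{so that}\quad\|K\|_{(p)}\le2\Delta_p(t).
\]
Let $g\in H^\infty_+$. We integrate \eqref{Z} with $\eta=h$ in time, divide by $h$, and let $h\downarrow0$. By \eqref{BE}, the last term of \eqref{Z} disappears in the limit. Moreover, $\Ld_jZ_j(h)g=U_j^*L_{u_j}S_h^*U_jg\to\Ld_jg$ in $L^2$, boundedly in time, since $S_h^*$ is a strongly continuous semigroup of contractions on $H^1_+$. As $Z_1(0,h)=Z_2(0,h)$, we obtain
\begin{align}
h^{-1}\big(Z_1(h)-Z_2(h)\big)g\longrightarrow Kg
\qquad\text{and}\qquad h^{-1}E_hVg\longrightarrow0
\qquad\text{in }L^2,
\label{gen}
\end{align}
where the second limit follows from \eqref{V2} and \eqref{BE}. The $L^2$-norms of $u_1,u_2$ affect only the rate of convergence in \eqref{gen}, which we do not use.

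Consider the continuous $L^2$-valued functions
\[
\gamma_1(\sigma)=Z_1(\eta-\sigma)Z_2(\sigma)g\quad(0\le\sigma\le\eta),\qquad
\gamma_2(\sigma)=S_\sigma VZ_2(\sigma)g\quad(\sigma\ge0).
\]
Their increments are
\begin{align*}
\gamma_1(\sigma+h)-\gamma_1(\sigma)&=-Z_1(\eta-\sigma-h)\big(Z_1(h)-Z_2(h)\big)Z_2(\sigma)g,\\
\gamma_2(\sigma+h)-\gamma_2(\sigma)&=-S_\sigma\big(V-S_hVZ_2(h)\big)Z_2(\sigma)g.
\end{align*}
We apply \eqref{V1} and \eqref{gen} to $Z_2(\sigma)g\in H^\infty_+$. It follows that $\gamma_1$ and $\gamma_2$ have the right derivatives $-Z_1(\eta-\sigma)KZ_2(\sigma)g$ and $-S_\sigma U_1KZ_2(\sigma)g$. These are continuous in $\sigma$, so $\gamma_1$ and $\gamma_2$ are $C^1$. Since $\gamma_2(\sigma)\to0$ as $\sigma\to\infty$, integration gives
\begin{align*}
\big(Z_1(\eta)-Z_2(\eta)\big)g&=\int_0^\eta Z_1(\eta-\sigma)KZ_2(\sigma)g\,d\sigma,\\
Vg&=\int_0^\infty S_\sigma U_1KZ_2(\sigma)g\,d\sigma.
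\end{align*}
The first identity and \eqref{ideal} give \eqref{C1}. The second gives \eqref{C2}, because \eqref{S2} and Lemma \ref{LEM:bd} imply
\begin{align}
\|S_\sigma U_1KZ_2(\sigma)\|_{p\to-3}\les\jb\sigma^{-\frac52}\|K\|_{(p)}\jb\sigma^{\frac12}=\jb\sigma^{-2}\|K\|_{(p)}.
\label{V3}
\end{align}

\smallskip\noindent
\emph{Case 2: $\M=\T$.} Now let $h=2\pi$ and $K(t)=Z_1(t,h)-Z_2(t,h)$. For $\eta=h$, the last term in \eqref{Z} vanishes. Thus $K(0)=0$ and
\[
\dt K=i(2h\Ld_1+h^2)K+2ih(\Ld_1-\Ld_2)Z_2(h).
\]
With $G(t)=\exp\big(it(2hL_{u_1(0)}+h^2)\big)$, Duhamel's formula reads
\[
K(t)=2ih\int_0^tG(t-t')\Big[(\Ld_1-L_{u_1(0)})K+(\Ld_1-\Ld_2)Z_2(h)\Big](t')\,dt'.
\]
By Lemma \ref{LEM:bd}, \eqref{Ld}, and \eqref{S3}, the operators $G$, $\Ld_1-L_{u_1(0)}$, and $Z_j(h)$ have norm $O(1)$ on $H^{\pm1/2}_+$. Hence \eqref{ideal} and Gronwall's inequality give $\|K(t)\|_{(p)}\les\Delta_p(t)$. The estimate \eqref{C1} follows from
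\[
Z_1(nh)-Z_2(nh)=\sum_{k=0}^{n-1}Z_1\big((n-1-k)h\big)KZ_2(kh).
\]
By \eqref{V2} and Lemma \ref{LEM:Lax}\,(iii), $E_hV=0$. Iterating \eqref{V1}, we get
\[
Vg=\sum_{k=0}^\infty S_{(k+1)h}U_1KZ_2(kh)g.
\]
Estimating each term as in \eqref{V3} gives \eqref{C2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:stab}]
Put $J(t)=\int_0^t\|f_1-f_2\|_{H^3}dt'$ and $b=u_1(0)-u_2(0)$. By \eqref{Ld} and \eqref{S3},
\begin{align*}
\Ld_1(t)-\Ld_2(t)&=T_b+\int_0^tU_1^*T_{f_1-f_2}U_1\,dt'\\
&\quad+\int_0^t\!\int_{\eta>0}\Big[\ft f_2(t',\eta)\,(Z_1-Z_2)(t',\eta)^*+\ft f_2(t',-\eta)\,(Z_1-Z_2)(t',\eta)\Big]d\mu(\eta)\,dt'.
\end{align*}
Lemma \ref{LEM:bd}, \eqref{C1}, and the bound in \eqref{S3} give
\[
\|\Ld_1(t)-\Ld_2(t)\|_{(p)}\les\|T_b\|_{(p)}+J(t)+\Delta_p(t).
\]
By Gronwall's inequality and \eqref{C2}, we conclude that
\begin{align}
\sup_{0\le t'\le t}\|V(t')\|_{p\to-3}\les\Delta_p(t)\les\|T_b\|_{(p)}+J(t),\qquad p=\pm\tfrac12.
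\label{V4}
\end{align}

Next, write $(u_1-u_2)_+=Vw_1+U_2(w_1-w_2)$. By \eqref{Ld},
\[
w_1(t)-w_2(t)=b_++\int_0^t\Big[U_1^*(f_1-f_2)_++V^*(f_2)_+\Big]dt'.
\]
We estimate this in $H^{-\frac12}$, using $\|V^*\|_{3\to-\frac12}\le\|V^*\|_{3\to-p}=\|V\|_{p\to-3}$. With Lemma \ref{LEM:bd} and \eqref{V4}, we obtain, for either value of $p$,
\begin{align}
\|u_1(t)-u_2(t)\|_{H^{-3}}\les\|V(t)w_1(t)\|_{H^{-3}}+d+\|T_b\|_{(p)}+J(t).
\label{V5}
\end{align}

Suppose first that $u_1(0)=u_2(0)$, and take $p=-\frac12$. Since $\|w_1(t)\|_{H^{-1/2}}\les1$, \eqref{V4} and \eqref{V5} give
\begin{align}
\|u_1(t)-u_2(t)\|_{H^{-3}}\les J(t).
\label{V6}
\end{align}

Suppose instead that $f_1=f_2$, and take $p=\frac12$. Lemma \ref{LEM:T} gives $\|T_b\|_{(1/2)}\le4d$, so $\|V\|_{\frac12\to-3}\les d$ by \eqref{V4}. We also have $\|V\|_{-\frac12\to-3}\les1$ by Lemma \ref{LEM:bd}. By \eqref{Ld}, $w_1(t)$ is the sum of $\Pi P_{>N}u_1(0)$ and a function whose $H^{\frac12}$-norm is $O(1+\|P_{\le N}u_1(0)\|_{H^{1/2}})$. Hence \eqref{V5} gives
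\begin{align}
\|u_1(t)-u_2(t)\|_{H^{-3}}\les d\,\big(1+\|P_{\le N}u_1(0)\|_{H^{1/2}}\big)+\|P_{>N}u_1(0)\|_{H^{-1/2}}.
\label{V7}
\end{align}

In the general case, Lemma \ref{LEM:exist} provides a smooth solution $(u_3,f_1)$ with $u_3(0)=u_2(0)$. Since $\|f_1(t)\|_{H^3}\les1$, all three solutions belong to $\Sol(\Omega,R',T)$ for some $R'=R'(\Omega,R,T)$. Applying \eqref{V7} to $u_1,u_3$ and \eqref{V6} to $u_3,u_2$ proves \eqref{stab}.
\end{proof}

\section{Ill-posedness}\label{SEC:4}

In Subsection \ref{SEC:profile}, we construct a profile on the line. In Subsection \ref{SEC:infl}, we concentrate it and prove Theorem \ref{THM:1}\,(ii) in both geometries.

\subsection{A profile on the real line}\label{SEC:profile}

Here $\M=\R$, and $\|\phi\|^2_{\dot H^{-1/2}}=\int|\xi|^{-1}|\ft\phi|^2d\mu$.

\begin{lemma}\label{LEM:profile}
Given $\eps>0$ and an integer $n\ge1$, there exist a real-valued function $\Phi$ with $\ft\Phi\in C^\infty_c(\R\setminus\{0\})$ and a function $g$ with $\ft g\in C_c^\infty((0,\infty))$ such that
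\begin{align}
\|\Phi\|_{\dot H^{-1/2}}<\eps
\qquad\text{and}\qquad
|\jb{\Phi,g}|^2>n\big(\|g\|_{L^2}^2+\|L_\Phi g\|_{L^2}^2\big).
\label{profile}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: a small potential with eigenvalue $-1$.} This step adapts an idea from \cite{GKT}. For large $\rho$, let $0\le\chi\le1$ be smooth and even, equal to $1$ for $1\le|\xi|\le\rho$, and supported in $\frac12\le|\xi|\le2\rho$. Define $\phi$ and $k$ by
\[
\ft\phi=-(\log\rho)^{-\frac34}\chi,\qquad \ft k(\xi)=\xi^{-1}\mathbf 1_{[1,2\rho]}(\xi).
\]
Then $\|\phi\|^2_{\dot H^{-1/2}}\les(\log\rho)^{-\frac12}$. The Fourier transform of $|k|^2$ is even and nonnegative. For $1\le\xi\le\rho$, it satisfies
\[
\ft{|k|^2}(\xi)\ge\frac1{2\pi}\int_1^\xi\frac{d\zeta}{\zeta(\zeta+\xi)}\ge\frac{\log\xi}{4\pi\xi}.
\]
Therefore
\[
\jb{k,L_\phi k}\le\frac{\log(2\rho)}{2\pi}-\frac{(\log\rho)^{\frac54}}{8\pi^2}.
\]
Fix $\rho$ so large that this is negative and $\|\phi\|_{\dot H^{-1/2}}<\eps/n$. Since $T_\phi(D+1)^{-1}$ is Hilbert-Schmidt, Weyl's theorem shows that $L_\phi$ has essential spectrum $[0,\infty)$. Hence $L_\phi$ has a negative eigenvalue. The scaling $\phi\mapsto c\phi(c\,\cdot)$, $c>0$, preserves the $\dot H^{-\frac12}$-norm and multiplies the spectrum by $c$. We may thus assume that $L_\phi\psi=-\psi$ for some $\psi\in H^1_+$ with $\|\psi\|_{L^2}=1$.

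\smallskip\noindent
\emph{Step 2: the identity $|\jb{\phi,\psi}|^2=2\pi$.} This is due to Wu \cite{Wu}; we include a proof. The function $\beta=\ft{\phi\psi}$ is continuous, and $\beta(0)=\jb{\phi,\psi}$. The eigenvalue equation says that $\ft\psi(\xi)=-\beta(\xi)/(1+\xi)$ for $\xi>0$. By \eqref{S1}, $[S_\eta^*,L_\phi]=\eta S_\eta^*+S_\eta^*T_\phi E_\eta$. Hence
\[
0=\jb{\psi,[S_\eta^*,L_\phi]\psi}
=\eta\jb{\psi,S_\eta^*\psi}-\frac1{2\pi}\int_0^\eta\frac{\overline{\beta(\xi-\eta)}\,\beta(\xi)}{1+\xi}\,d\xi.
\]
Dividing by $\eta$ and letting $\eta\downarrow0$, we get $|\beta(0)|^2=2\pi$.

Now $\|\psi\|_{L^2}^2+\|L_\phi\psi\|_{L^2}^2=2<2\pi$. Approximating $\psi$ in $H^1_+$, we find $g_0$ with $\ft g_0\in C_c^\infty((0,\infty))$ and
\begin{align}
|\jb{\phi,g_0}|^2>\|g_0\|_{L^2}^2+\|L_\phi g_0\|^2_{L^2}.
\label{g0}
\end{align}

\smallskip\noindent
\emph{Step 3: superposition.} Let $\Phi=\sum_{j=1}^n\phi(\cdot-j\ell)$ and $g=\sum_{j=1}^ng_0(\cdot-j\ell)$. Then $\|\Phi\|_{\dot H^{-1/2}}<\eps$. As $\ell\to\infty$, translates with distinct indices become orthogonal, and their products tend to $0$ in $L^2$. Hence
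\[
\jb{\Phi,g}\to n\jb{\phi,g_0},\qquad
\|g\|_{L^2}^2\to n\|g_0\|_{L^2}^2,\qquad
\|L_\Phi g\|_{L^2}^2\to n\|L_\phi g_0\|_{L^2}^2.
\]
By \eqref{g0}, \eqref{profile} holds for large $\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{THM:1}\,(ii)}\label{SEC:infl}

Undoing \eqref{Gal} does not decrease the second norm in \eqref{inflation}. We may therefore work with \eqref{ILW2}, and assume on the circle that $u_*$ has mean zero.

Choose a real-valued function $\varphi$, of mean zero on the circle, such that $\ft\varphi$ is bounded and compactly supported and $\|\varphi-u_*\|_{H^s}<\frac\eps2$. Fix an integer
\begin{align}
n>\eps^{-1}+2+\sup|\ft\varphi|,
\label{n}
\end{align}
and let $\Phi$ and $g$ be given by Lemma \ref{LEM:profile} with $\frac\eps2$ in place of $\eps$. From now on, $\ld\ge1$ is a large parameter. Implicit constants may depend on $\dl$ and on all the objects just fixed, but not on $\ld$.

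\smallskip\noindent
\emph{Step 1: the initial data.} For a Schwartz function $a$ on $\R$, define $a_\ld$ on $\M$ by $\ft{a_\ld}(\xi)=\ld^{-\frac12}\ft a(\xi/\ld)$. On the line, $a_\ld(x)=\ld^{\frac12}a(\ld x)$. On the circle, $a_\ld$ is the periodization of this function. For Schwartz functions $a$ and $b$, we have $\ld^{-1}Da_\ld=(Da)_\ld$ and, as $\ld\to\infty$,
\begin{align}
\jb{a_\ld,b_\ld}\to\jb{a,b},\qquad
\|\Pi a_\ld\|_{L^2(\M)}\to\|\Pi a\|_{L^2(\R)},\qquad
\|\ld^{-\frac12}a_\ld b_\ld-(ab)_\ld\|_{L^2(\M)}\to0.
\label{scale}
\end{align}
On the line, these are identities. On the circle, the first two express the convergence of Riemann sums. The third holds because the products of distinct translates in the periodizations sum to $O(\ld^{-1})$ uniformly, by the rapid decay of $a$ and $b$.

Let $u$ be the smooth solution to \eqref{ILW2} with initial data
\[
u_0=\varphi+\ld^{\frac12}\Phi_\ld.
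\]
This function has mean zero on the circle. Since $s\le-\frac12$,
\[
\|\ld^{\frac12}\Phi_\ld\|^2_{H^s}\le\int_{\xi\ne0}|\xi|^{-1}|\ft\Phi(\xi/\ld)|^2d\mu(\xi)\longrightarrow\|\Phi\|^2_{\dot H^{-1/2}(\R)}.
\]
Thus $\|u_0-u_*\|_{H^s}<\eps$ for large $\ld$. As $A_\dl$ is skew-adjoint, we also have
\begin{align}
\|u(t)\|_{L^2}^2=\|u_0\|_{L^2}^2=O(\ld).
\label{mass}
\end{align}

\smallskip\noindent
\emph{Step 2: a spectral lower bound.} Put $y=\Pi u_0$. Let $\nu_\ld$ be the spectral measure of the self-adjoint operator $\ld^{-1}L_{u_0}$ for the vector $\ld^{-\frac12}y$. Its total mass is $O(1)$. By \eqref{scale},
\[
\jb{\ld^{-\frac12}y,g_\ld}\to\jb{\Phi,g},\qquad
\|g_\ld\|_{L^2}\to\|g\|_{L^2},\qquad
\|\ld^{-1}L_{u_0}g_\ld\|_{L^2}\to\|L_\Phi g\|_{L^2}.
\]
For the last limit, note that $\ld^{-1}L_{u_0}g_\ld=\Pi(Dg+\Phi g)_\ld+o(1)$ in $L^2$. The spectral theorem and the Cauchy-Schwarz inequality give
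\[
|\jb{\ld^{-\frac12}y,g_\ld}|^2\le\big(\|g_\ld\|_{L^2}^2+\|\ld^{-1}L_{u_0}g_\ld\|_{L^2}^2\big)\int_\R\frac{d\nu_\ld(z)}{1+z^2}.
\]
By \eqref{profile}, the last integral exceeds $n$ for large $\ld$. Define
\[
F_\ld(\theta)=\int_0^\theta\!\int_\R e^{i\theta'z}\,d\nu_\ld(z)\,d\theta',
\qquad I_\ld(\theta)=\int_0^\theta|F_\ld(\theta')|\,d\theta'.
\]
By Fubini's theorem,
\[
\int_0^\infty e^{-\theta}I_\ld(\theta)\,d\theta
=\int_0^\infty e^{-\theta}|F_\ld(\theta)|\,d\theta
\ge\operatorname{Re}\int_\R\frac{d\nu_\ld(z)}{1-iz}
=\int_\R\frac{d\nu_\ld(z)}{1+z^2}>n.
\]
Since $I_\ld(\theta)=O(\theta^2)$, there is $\Theta>0$, independent of $\ld$, such that $\int_\Theta^\infty e^{-\theta}I_\ld\,d\theta\le1$. As $\int_0^\infty\theta e^{-\theta}d\theta=1$, for every large $\ld$ there exists $\theta_\ld\in(0,\Theta]$ with $I_\ld(\theta_\ld)>(n-1)\theta_\ld$.

On the line, set $t_\ld=\theta_\ld/(4\pi\ld)$. On the circle, choose $\theta\in(0,\theta_\ld]$ with $|F_\ld(\theta)|>n-1$, and set $t_\ld=\theta/(4\pi\ld)$. In both cases,
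\begin{align}
0<t_\ld\le\Theta\ld^{-1}
\qquad\text{and}\qquad
\int_{(0,2\pi]}|F_\ld(2\ld t_\ld\xi)|\,d\mu(\xi)>n-1.
\label{time}
\end{align}

\smallskip\noindent
\emph{Step 3: the low frequencies of the solution.} We claim that, for large $\ld$,
\begin{align}
\ft u(t,\xi)=\ft\varphi(\xi)+iF_\ld(2\ld t\xi)+O(\ld^{-\frac12}),
\label{asym}
\end{align}
uniformly in $0\le t\le\Theta\ld^{-1}$ and $\xi\in\ft\M\cap(0,2\pi]$.

For such $\xi$ and large $\ld$, we have $\ft u_0(\xi)=\ft\varphi(\xi)$. By \eqref{ILW2},
\[
\dt\ft u(t,\xi)=i\xi\big(\xi+q_\dl(\xi)\big)\ft u(t,\xi)+i\xi\,\ft{u^2}(t,\xi),
\]
with $q_\infty=0$. On the line, we use the representative of $\ft u(t)$ obtained by solving this equation for each $\xi$, which is possible since $u^2\in C(\R;L^1)$. By \eqref{mass}, $|\ft{u^2}|=O(\ld)$, so $\ft u(t,\xi)=O(1)$ in the stated range. The convolution defining $\ft{u_+^2}(t,\xi)$ involves only frequencies in $[0,\xi]$, so it is $O(1)$ as well. Moreover, with the notation of Lemma \ref{LEM:Lax} for $f=A_\dl u$,
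\[
\ft{u^2}(\xi)=\ft{u_+^2}(\xi)+2\jb{u_+,S_\xi^*u_+}=\ft{u_+^2}(\xi)+2\jb{w,Z(t,\xi)w}.
\]
It follows that
\begin{align}
\dt\ft u(t,\xi)=2i\xi\jb{w(t),Z(t,\xi)w(t)}+O(1).
\label{ODE}
\end{align}

By Lemma \ref{LEM:A} and \eqref{mass}, $\|f\|_{H^3}=O(\ld^{\frac12})$. Since $t=O(\ld^{-1})$, \eqref{Ld} gives
\[
\|w(t)-y\|_{L^2}+\|\Ld(t)-L_{u_0}\|_{0\to0}=O(\ld^{-\frac12}).
\]
By \eqref{Z} and \eqref{BE}, the operator $\dt Z(t,\xi)-2i\xi L_{u_0}Z(t,\xi)$ therefore has norm $O(\ld^{\frac12})$ on $L^2_+$. Duhamel's formula yields
\[
\|Z(t,\xi)-e^{2it\xi L_{u_0}}S_\xi^*\|_{0\to0}=O(\ld^{-\frac12}).
\]
In addition, $\|S_\xi^*y-y\|_{L^2}=O(1)$. Indeed, $\varphi$ contributes $O(1)$, while $\ft\Phi(\frac{\zeta+\xi}\ld)-\ft\Phi(\frac\zeta\ld)$ is $O(\ld^{-1})$ and is supported in $|\zeta|\les\ld$. Since $\|y\|_{L^2}=O(\ld^{\frac12})$, these bounds give
\[
\jb{w(t),Z(t,\xi)w(t)}=\jb{y,e^{2it\xi L_{u_0}}y}+O(\ld^{\frac12})
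=\ld F_\ld'(2\ld t\xi)+O(\ld^{\frac12}).
\]
We insert this in \eqref{ODE} and integrate in time to obtain \eqref{asym}.

\smallskip\noindent
\emph{Step 4: conclusion.} In both geometries, $\mu(\ft\M\cap(0,2\pi])=1$. By the Cauchy-Schwarz inequality, \eqref{asym}, and \eqref{time},
\[
\|P_{\le2\pi}u(t_\ld)\|_{L^2}\ge\int_{(0,2\pi]}|\ft u(t_\ld,\xi)|\,d\mu(\xi)
\ge n-1-\sup|\ft\varphi|-O(\ld^{-\frac12}).
\]
For large $\ld$, the right-hand side exceeds $\eps^{-1}$ by \eqref{n}, and $t_\ld<\eps$. This proves Theorem \ref{THM:1}\,(ii). \qed

\end{document}
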